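\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}

\title[The Bethe--Sommerfeld conjecture for periodic metrics]
{The Bethe--Sommerfeld conjecture for almost every nearly flat periodic metric in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P20, 35J15, 47A75, 37J40}
\keywords{Periodic operators, spectral gaps, Bloch determinant, KAM tori}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Laplacian of almost every nearly flat periodic metric on $\R^d$, $d\ge3$, has only finitely many spectral gaps. The same holds for almost every weakly modulated acoustic medium, and for the Schr\"odinger operator of any fixed nearly flat metric with almost every potential. The proof rests on a deterministic result: a gap at high energy forces a large cluster of almost equal Bloch eigenvalues. We obtain it by counting the zeros of a Bloch determinant at complex quasimomentum, with no analysis of the resonant zones.
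\end{abstract}

\section{Introduction}

This paper deals with the high energy spectrum of the operator
\begin{equation}\label{H}
H=H(A,\rho,V):=\rho^{-1}\big(D\cdot AD+V\big),\qquad D=-i\nabla,
\end{equation}
in $L^2(\R^d,\rho\,dx)$. The positive definite matrix $A(x)$, the density $\rho(x)>0$ and the potential $V(x)$ are real and periodic with respect to a lattice $\Gamma$. The Laplacian $-\Delta_g$ of a periodic metric corresponds to $\rho=\sqrt{\det g}$, $A=\rho g^{-1}$, $V=0$. The spectrum $\sigma(H)$ is a union of bands, and we ask whether the number of gaps between them is finite.

For $-\Delta+V$ and $d\ge2$, finiteness is the conjecture of Bethe and Sommerfeld \cite{SB}. It was proved for $d=2$ in \cite{PoSk,DT}, for $d=3$ in \cite{Sk} and for $d=4$ in \cite{HM}. Parnovski \cite{Pa} settled all dimensions; see also \cite{Ka,Ve}. Parnovski and Sobolev \cite{PaSo} extended the result to general periodic perturbations of lower order, including magnetic potentials. Quasi-periodic potentials with generic frequencies are treated in \cite{KPS}. We refer to \cite{Ku} for a survey.

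In all these works the principal part has constant coefficients. Much less is known otherwise, although variable principal parts are the rule for classical waves. Suitable metrics and media of high contrast have gaps, and their number can be arbitrarily large \cite{DH,Gr,FK}. Vorobets \cite{Vo} proved finiteness for certain two-dimensional photonic crystals in which the variables separate. We know of no such result for a non-separable variable principal part in dimension $d\ge3$.

The difficulty is that a modulation of the metric, however weak, is not a perturbation of lower order. The resonant zones fill a fixed proportion of the energy surface, and the geodesic flow in them is not understood. KAM theory gives accurate quasimodes outside these zones \cite{La,CdV}, but quasimodes only show that the gaps are narrow. A tiny interaction between a quasimode and an unknown state may still open a gap.

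In the first part of the paper we show that there are too few unknown states to open a gap in this way, unless many Bloch eigenvalues almost coincide (Theorem \ref{det}). This holds for all coefficients close to constant ones. In the second part we show that such coincidences do not occur for almost every choice of one scalar coefficient (Theorem \ref{ran}). Together these give finiteness of the number of gaps (Theorem \ref{main}).

Section \ref{S2} contains the statements and an outline of the proofs. The two parts are proved in Sections \ref{S3} and \ref{S4}. The quasimodes are constructed in Appendix \ref{App}.

\medskip
\textbf{Notations:} $\Gamma^*$ is the dual lattice, $\T=\R^d/\Gamma$ and $\T^*=\R^d/\Gamma^*$. After a rotation and a dilation, which affect only constants, $e_1$ is a primitive vector of $\Gamma^*$. We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and $\|\cdot\|_1$ is the trace norm. The constants $C,c>0$ depend only on $d$ and $\Gamma$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $h\to0$ and may depend on all fixed data; $h$ is always small enough in terms of these data. We write $h^{-*}$ for a negative power of $h$ whose exponent depends \emph{only on $d$}.

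\section{Statement of the results}\label{S2}

Throughout, $d\ge3$ and $K\ge K_0$ is an integer, where $K_0$ is large and depends only on $d$. We assume
\begin{equation}\label{near}
A,\rho,V\in C^K(\T),\qquad \|A-I\|_{C^K}+\|\rho-1\|_{C^K}\le\eps_0 .
\end{equation}
The potential need not be small. Let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the Bloch eigenvalues of $H$, that is, the eigenvalues on $\T$ of \eqref{H} with $D$ replaced by $D+k$. Their ranges form $\sigma(H)$. Put
$$
N(E,k):=\#\{j;\ \lambda_j(k)<E\},\qquad
M(E,k):=\#\{j;\ |\lambda_j(k)/E-1|\le E^{-11K/20}\}.
$$

\subsection{Gaps and clusters of Bloch eigenvalues}

\begin{theorem}\label{det}
For every $m\in\mathbb N$ there are $\eps_0,c_0>0$, depending only on $d,\Gamma,K,m$, with the following property. If \eqref{near} holds, then every sufficiently large $E\notin\sigma(H)$ satisfies
$$
\int_{\T^*}\big(M(E,k)-m\big)_+\,dk\ \ge\ c_0 .
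$$
\end{theorem}

\subsection{Application to almost every medium}

Let $(\phi_j)$ be the real orthonormal basis of $L^2(\T)$ made of sines and cosines, and let $\gamma_j\in\Gamma^*$ be the frequency of $\phi_j$. Fix any $\eps_1\in(0,\eps_0]$ and set
\begin{equation}\label{W}
W:=\eps_1\sum_j w_j\langle\gamma_j\rangle^{-K-d-1}\phi_j\ \in C^K(\T),
\end{equation}
where the $w_j$ are independent and uniformly distributed in $[-1,1]$. Let $H_W$ be any one of the three operators
\begin{equation}\label{three}
H(A,\rho,V+W),\qquad H(A,e^W\rho,V),\qquad
H\big(e^{(d-2)W}A,\,e^{dW}\rho,\,e^{(d-2)W}V\big).
\end{equation}

\begin{theorem}\label{ran}
Assume \eqref{near} with $\eps_0=\eps_0(d,\Gamma,K)$ small. Almost surely, the operator $H_W$ satisfies $M(E,k)\le 40(d+2)$ for all sufficiently large $E$ and all $k\in\T^*$.
\end{theorem}

Our main result is a consequence of these two theorems.

\begin{theorem}[Finiteness of the number of gaps]\label{main}
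Let $d\ge3$ and $K\ge K_0$. There is $\eps_0=\eps_0(d,\Gamma,K)>0$ such that, for all $A,\rho,V$ satisfying \eqref{near} and almost every $W$, the spectrum of $H_W$ contains a half-line. In particular it has finitely many gaps.
\end{theorem}

\subsection{Examples and comments}

If $H=-\Delta_g$, the third operator in \eqref{three} is the Laplacian of $e^{2W}g$. Thus the Bethe--Sommerfeld property holds for almost every nearly flat metric in each conformal class. The second operator is the acoustic operator with a modulated density. The first shows that $-\Delta_g+V$ has finitely many gaps for \emph{every} nearly flat metric $g$ and almost every $V$. A linear change of variables replaces $I$ in \eqref{near} by any constant positive definite matrix.

The unperturbed coefficients and the amplitude $\eps_1$ are arbitrary. Hence the property is prevalent in the sense of \cite{HSY}, and in particular dense, in a $C^K$ neighbourhood of the constant media. We do not prove that the exceptional set is empty, and we make no claim for media far from constant ones. The condition $d\ge3$ is used in Lemma \ref{pairs} and in Propositions \ref{compare} and \ref{fluct}.

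\subsection{Outline of the proofs}

If $E$ lies in a gap, then $N(E,k)$ does not depend on $k$. As in \cite{DT,Sk}, we look for a contradiction by showing that it fluctuates.

Put $h=E^{-1/2}$. The KAM tori give an approximate Fermi surface $\Sigma\subset\R^d$. Its image in $\T^*$ meets a circle in the direction $e_1$ at about $\fn\asymp h^{1-d}$ points on average. We complexify the quasimomentum along these circles, following Thomas \cite{Th}, and count the zeros of a Bloch determinant by Jensen's formula; compare \cite{Av}. There are at most about $\fn$ zeros near the real axis. A maximum principle argument of the type used by Tang and Zworski \cite{TZ} attaches a zero to almost every crossing with $\Sigma$. So the KAM tori account for nearly all the zeros, and the derivative of a smoothed counting function is close to a signed surface measure on $\Sigma$.

At the scale $a/\fn$, the image of $\Sigma$ looks like a family of hyperplanes. Transversal hyperplanes are uncorrelated, a fact known for stationary line processes \cite{Da}. Hence the counting function fluctuates by $c\sqrt a$ on a set of positive measure. In a gap, only a cluster of that many eigenvalues can absorb such a fluctuation. This gives Theorem \ref{det}.

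For Theorem \ref{ran} we observe that, at the relevant frequencies, $W$ acts as a sum of independent perturbations of rank one. We then use the proof by Combes, Germinet and Klein \cite{CGK} of Minami's estimate \cite{Mi} and its higher order versions.

\section{Proof of the result on gaps and clusters}\label{S3}

Let $\eps>0$ be small. It will be fixed at the end of the section in terms of $d,\Gamma,m$, and $\eps_0$ is small in terms of $\eps$ and $K$. In this section $\E$ and $\Prob$ refer to the normalized Lebesgue measure on $\T^*$.

We have $\rho^{1/2}H\rho^{-1/2}=D\cdot GD+q$, with $G=A/\rho$ and a real $q\in C^{K-2}$. For $k\in\mathbb C^d$ put
$$
P(k):=h^2\big((D+k)\cdot G(D+k)+q\big)\quad\text{in }L^2(\T),\qquad h=E^{-1/2}.
$$
We use the parameters
$$
\eta:=h^{6K/5},\qquad z:=1+i\eta,\qquad r:=h^{9K/20},\qquad
\fn:=2\,\mathrm v\,h^{1-d}/|\T^*|,
$$
where $\mathrm v$ is the volume of the unit ball of $\R^{d-1}$.

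\subsection{The Bloch determinant}

The function $\cD(k):=\det\big(1-e^{z-P(k)}\big)$ is entire and $\Gamma^*$-periodic. For real $k$ each factor has negative imaginary part, so $\cD(k)\neq0$. Put
$$
\cN(k):=-\frac1\pi\sum_j\arg\big(1-e^{z-h^2\lambda_j(k)}\big),\qquad \arg\in(-\pi,0).
$$
If $|\lambda-1|\ge h^{11K/10}$ and $\lambda\ge-1$, then $|\arg(1-e^{z-\lambda})+\pi1_{\lambda<1}|\le Ch^{K/10}e^{-\lambda}$. Hence
\begin{equation}\label{smooth}
|\cN(k)-N(E,k)|\le M(E,k)+1 .
\end{equation}

\begin{lemma}\label{count}
{\rm(i)} For $|\Im k|\le1/h$ we have $|\cD(k)|\le e^{Ch^{-d}}$ and, if $\cD(k)\ne0$,
$$\|(P(k)-z)^{-1}\|\le e^{Ch^{-d}}/|\cD(k)|.$$
For real $k$ we have $|\cD(k)|\ge e^{-Ch^{-d}}$.

{\rm(ii)} For every real $k$, the function $t\mapsto\cD(k+te_1)$ has at most $(1+\eps)\fn$ zeros in $\{|\Im t|\le1\}/\mathbb Z$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $P_0=h^2(D+k)^2$ and $P_w=P_0+w(P-P_0)$. For $|\Im k|\le1/h$ and complex $|w|\le c/\eps_0$, the operator $P_w$ is sectorial and $\Re P_w\ge\frac12h^2|D+\Re k|^2-C$. Therefore
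$$\|e^{-P_w}\|_1\le\operatorname{tr}e^{-\Re P_w}\le Ch^{-d}.$$
This gives the upper bound on $\cD$. The resolvent bound follows from
$$(P-z)^{-1}=(1-e^{z-P})^{-1}\int_0^1e^{t(z-P)}dt$$
and the inequality $\|\det(1-T)(1-T)^{-1}\|\le e^{\|T\|_1}$ of \cite[Ch.~V]{GK}. The Schwarz lemma in $w$ gives
\begin{equation}\label{trace}
\|e^{-P}-e^{-P_0}\|_1\le C\eps_0h^{-d}.
\end{equation}

Define the even function
$$
J(\tau):=\int_{\R^d}\log\big|1-e^{1-(\xi+i\tau e_1)^2}\big|\,d\xi .
$$
Write $\xi=(\xi_1,\xi')$. For small $\tau>0$, the function $1-e^{1-|\xi'|^2-\xi_1^2}$ has two zeros in $|\Im\xi_1|\le\tau$ if $|\xi'|^2\le1+\tau^2$, and none otherwise. By Jensen's formula for a strip,
\begin{equation}\label{Jt}
J(\tau)-J(0)\le2\pi\tau\,\mathrm v\,(1+\tau^2)^{(d-1)/2}.
\end{equation}

Let $k$ be real. Dirichlet--Neumann bracketing on cells of size $h^{1/2}$ gives Weyl's law for $P(k)$ with remainder $O(h^{1/2-d})$, uniformly in $k$ and at bounded energies. The eigenvalues within $h^{1/2}$ of $1$ thus contribute $O(h^{1/2-d}|\log\eta|)=o(h^{-d})$ to $\log|\cD(k)|$. For the others we use $|1-e^{z-\lambda}|\ge|1-e^{1-\lambda}|$ and Weyl's law. We obtain
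\begin{equation}\label{low}
h^d|\T^*|\log|\cD(k)|\ge J(0)-C\eps_0-o(1),
\end{equation}
which completes (i).

At the points $k\pm i\tau h^{-1}e_1$ the operator $T=1-e^{z-P_0}$ is diagonal. For small $\beta>0$, let $T_\beta$ be obtained by replacing its eigenvalues of modulus less than $\beta$ by $\beta$. By \eqref{trace},
$$
\log|\cD|\le\log|\det T_\beta|+\beta^{-1}\big(\|T-T_\beta\|_1+C\eps_0h^{-d}\big).
$$
Here $\beta^{-1}\|T-T_\beta\|_1$ is at most twice the number of modified eigenvalues. Passing to the limit in Riemann sums, we get
\begin{equation}\label{up}
h^d|\T^*|\log|\cD(k\pm i\tau h^{-1}e_1)|\le J(\tau)+\delta_\tau(\beta)+C\eps_0/\beta+o(1),
\end{equation}
where $\delta_\tau(\beta)\to0$ as $\beta\to0$.

Put $f(y)=\int_0^1\log|\cD(k+(t+iy)e_1)|\,dt$. Jensen's formula reads
$$f(y)+f(-y)-2f(0)=2\pi\sum_j(y-|\Im t_j|)_+,$$
the sum being over the zeros modulo $\mathbb Z$. We take $y=\tau/h$, insert \eqref{Jt}--\eqref{up}, and choose first $\tau$, then $\beta$, then $\eps_0$ small. This gives (ii).
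\end{proof}

By (i), Jensen's inequality and the Borel--Carath\'eodory inequality, we have for real $k$
\begin{equation}\label{factor}
\cD(k+te_1)=e^{\varphi(t)}\prod_{|t_j|\le4}(t-t_j),\qquad |t|\le2,
\end{equation}
with $O(h^{-d})$ factors and $\Re\varphi=O(h^{-d})$. We take the logarithmic derivative and use that $k$ is arbitrary. This gives, for real $t$,
\begin{equation}\label{Poisson}
-\partial_t\cN(k+te_1)=\sum_j\Im\cot\pi(t-t_j)+\varphi_1(t),\qquad\varphi_1'=O(h^{-d}),
\end{equation}
where the sum is over the zeros counted in (ii). Each term is $\operatorname{sgn}\Im t_j$ times a Poisson kernel of mass one on $\R/\mathbb Z$, with centre $\Re t_j$ and width $|\Im t_j|$.

\subsection{An approximate Fermi surface}

Put $\Lambda=h^{-19/20}$. The following proposition is proved in Appendix \ref{App}.

\begin{proposition}\label{quasi}
There are a closed set $\Theta\subset\mathbb S^{d-1}$ of relative measure at least $1-\eps$ and maps $b,\omega:\Theta\to\R^d$, all independent of $h$, such that $b(\sigma)-\sigma$ and $\omega(\sigma)-2\sigma$ have supremum norms and Lipschitz constants at most $\eps$. Moreover, the following holds uniformly for $\sigma\in\Theta$.

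{\rm(i)} There is a real $C^2$ function $F=F_{\sigma,h}$ on $\{|\xi|\le\Lambda\}$ with
$$
F(0)=O(h),\qquad\nabla F(0)=\omega+o(h),\qquad|\nabla^2F-2hI|\le C\eps h .
$$

{\rm(ii)} Suppose that $|\xi_0|\le1$, $F(\xi_0)=0$, $|\partial_1F(\xi_0)|\ge h^{1/2}$ and
\begin{equation}\label{nonres}
|F(\xi_0+\gamma)|\ge h^{d+2}\qquad(\gamma\in\Gamma^*,\ 0<|\gamma|\le\Lambda/2).
\end{equation}
Then there are a real point $k_0=b/h+\xi_0+t_0e_1$ with $|t_0|\le h^{d+4}$, a real $v$ with the sign of $\partial_1F(\xi_0)$ and $|v|\ge h^2$, and $u_0,u_1\in H^2(\T)$ with $\|u_0\|=1$, $\|u_1\|\le h^{-*}$, such that
\begin{equation}\label{qm}
\big\|(P(k_0+te_1)-1-vt)(u_0+tu_1)\big\|\le h^{-*}r^2\qquad(t\in\mathbb C,\ |t|\le4r).
\end{equation}
\end{proposition}

Divide the faces of a cube centred at $0$ into equal small cubes, shrink these slightly, and project them radially to $\mathbb S^{d-1}$. We obtain cells of diameter comparable to $h$, at mutual distance at least $h^{3/2}$, which cover the sphere up to measure $o(1)$. In each cell $\Omega_j$ that meets $\Theta$ choose $\sigma_j\in\Theta$, and let $b_j,\omega_j,F_j$ be the corresponding data. Put
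$$
\tilde\Sigma_j:=\{b_j/h+\xi;\ |\xi|\le1,\ F_j(\xi)=0\},\qquad
\Sigma_j:=\{y\in\tilde\Sigma_j;\ y/|y|\in\Omega_j\},\qquad\Sigma:=\bigcup_j\Sigma_j .
$$
We take the cells so small that $\operatorname{diam}\Sigma_j$ is less than a quarter of the length of any nonzero vector of $\Gamma^*$.

Let $n=\nabla F_j/|\nabla F_j|$ be the unit normal, $n_1$ its first component, and $\nu_j=\omega_j/|\omega_j|$. By Proposition \ref{quasi}(i), $\tilde\Sigma_j$ is a graph over $\nu_j^\perp$ whose principal curvatures lie within $C\eps h$ of $h$. Also $|n(y)-hy-(\nu_j-b_j)|\le C\eps h$ on $\tilde\Sigma_j$. The Lipschitz bounds on $b$ and $\omega$ now give
\begin{equation}\label{Gauss}
|n(y)-n(y')-h(y-y')|\le C\eps h(1+|y-y'|),\qquad y\in\tilde\Sigma_j,\ y'\in\tilde\Sigma_l ,
\end{equation}
\begin{equation}\label{area}
\Big|\frac1{|\T^*|}\int_\Sigma|n_1|\,dS-\fn\Big|\le C\eps\fn .
\end{equation}
They also show that a spherical cap of radius $\theta\ge h$ contains at most $C(\theta/h)^{d-1}$ of the $\nu_j$. Put $\theta_{jl}=\min_\pm|\nu_j\pm\nu_l|$.

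\begin{lemma}\label{pairs}
For $0<s\le h^{3/2}$ and $0<\theta\le2$,
$$
\sum_{j\ne l,\ \theta_{jl}\le\theta}\operatorname{area}\{y\in\Sigma_j;\ \operatorname{dist}(y,\Sigma_l+\Gamma^*)\le s\}
\le C\big(s\,\fn^2\theta^{d-2}+\fn\sqrt{s/h}\big).
$$
\end{lemma}

\begin{proof}
For each pair, at most $C$ translates $\Sigma_l+\gamma$ matter. If $\theta_{jl}\ge Ch$, the defining function of such a translate has derivative at least $c\theta_{jl}$ in a fixed direction along $\tilde\Sigma_j$. The area is then at most $Cs/\theta_{jl}$. Since $d\ge3$, a dyadic summation over $\theta_{jl}$ gives the first term.

There remain at most $C\fn$ pairs. For these we write both surfaces as graphs over a ball of $\nu_j^\perp$, and let $f$ be the difference of the two heights. If $|\nu_j+\nu_l|\le Ch$, the surfaces bend in opposite directions. Then $\pm\nabla^2f\ge ch$, and the area is at most $C\sqrt{s/h}$.

If $|\nu_j-\nu_l|\le Ch$ and the pieces come within $s$ of each other, then $\gamma\neq0$, because the cells are separated. Also $f=O(h)$. By \eqref{Gauss}, the two normals over any point differ by $h\gamma$, up to an error $C\eps h|\gamma|$. So $f$ has derivative at least $ch$ in a fixed direction, and the area is at most $Cs/h\le C\sqrt{s/h}$.
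\end{proof}

Call $y=b_j/h+\xi_0\in\Sigma_j$ \emph{good} if $|n_1(y)|\ge h^{1/2}$, if \eqref{nonres} holds, and if $\operatorname{dist}(y,\Sigma_l+\Gamma^*)>h^{d+3}$ for all $l\ne j$.

\begin{lemma}\label{good}
The points of $\Sigma$ that are not good have area $o(\fn)$.
\end{lemma}

\begin{proof}
The first condition fails only on $O(h^{1/2}\fn)$ pieces, and the third is handled by Lemma \ref{pairs}. If $|\omega\cdot\gamma|\ge|\gamma|/10$, then \eqref{nonres} holds because $\nabla F=\omega+O(h^{1/20})$. Otherwise $\gamma$ is nearly tangent to $\tilde\Sigma_j$. The gradient of $F(\cdot+\gamma)-F$ lies within $C\eps h|\gamma|$ of $2h\gamma$, so \eqref{nonres} fails for this $\gamma$ on an area at most $Ch^{d+1}$ of $\Sigma_j$. There are $O(h^{-d})$ vectors $\gamma$, so each piece loses an area $O(h)$.
\end{proof}

\subsection{From quasimodes to zeros}

Put $r_1=h^{-d-2}r$. For $K_0$ large, $r_1\le h^{d+4}$.

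\begin{lemma}\label{zero}
In the situation of Proposition \ref{quasi}(ii), the function $\cD(k_0+te_1)$ has a zero in $|t|<2r_1$. If it has exactly one zero $t_*$ there, counted with multiplicity, then $v\,\Im t_*>0$.
\end{lemma}

\begin{proof}
Assume that the disc contains at most one zero $t_*$, and put $t_*=0$ if there is none. Let $\cR(t)=(P(k_0+te_1)-z)^{-1}$. By Lemma \ref{count}(i) and \eqref{factor}, $(t-t_*)\cR(t)$ is holomorphic in $|t|\le r_1$, with norm at most
$$\exp O(h^{-d}|\log h|)\le\exp(h^{-d-1}).$$
On the real diameter its norm is at most $3r_1/\eta$. Seen from $|t|\le4r$, the circular boundary of either half-disc has harmonic measure $O(h^{d+2})$. The two-constants theorem therefore gives $\|(t-t_*)\cR(t)\|\le Cr_1/\eta$ for $|t|\le4r$. Choose $r'\in\{r,4r\}$ with $\big||t_*|-r'\big|\ge r$. Then
$$
\|\cR(t)\|\le h^{-*}/\eta\qquad\text{for }|t|=r'.
$$

Let $u(t)=u_0+tu_1$, let $e(t)$ be the vector estimated in \eqref{qm}, and put $\alpha=vt-i\eta$. The function $\phi(t)=\langle\cR(t)u(t),u(\bar t)\rangle$ is meromorphic, the scalar product being linear in the first variable. From
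$$\alpha\cR(t)u(t)=u(t)-\cR(t)e(t),\qquad\bar\alpha\cR(t)^*u(\bar t)=u(\bar t)-\cR(t)^*e(\bar t)$$
we get
$$
\alpha\phi(t)=\langle u(t),u(\bar t)\rangle-\alpha^{-1}\langle e(t),u(\bar t)\rangle+\alpha^{-1}\langle\cR(t)e(t),e(\bar t)\rangle .
$$
On $|t|=r'$ the right hand side is $1+O\big(h^{-*}(r+r^3/\eta)\big)$, and $r^3/\eta=h^{3K/20}$. Thus $\phi(t)=(1+o(1))/(vt)$ on this circle.

The integral of $\phi$ over the circle is therefore nonzero. So $\cD$ does vanish at $t_*$, and $|t_*|\le r'-r$. Cauchy's formula now gives $(t-t_*)\phi(t)=(1+o(1))/v$ for $|t|\le r'-r$. In particular
$$\phi(\Re t_*)=\frac{i\,(1+o(1))}{v\,\Im t_*}.$$
For real $t$ we have $\Im\phi(t)=\eta\|\cR(t)u(t)\|^2>0$. Hence $v\,\Im t_*>0$.
\end{proof}

Fix a nonzero radial function $0\le\psi_0\in C_0^\infty(\{|k|<1\})$ and a constant $a\ge1$. Put
$$s:=a/\fn,\qquad\psi_s(k):=s^{1-d}(\partial_1\psi_0)(k/s).$$
Let $\mu$ be the image in $\T^*$ of the signed measure $n_1\,dS$ on $\Sigma$, and define on $\T^*$
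$$
X:=\mu*\psi_s,\qquad Y:=-(\partial_1\cN)*\psi_s .
$$

\begin{proposition}\label{compare}
We have $\E|X-Y|\le C\eps a+o(1)$.
\end{proposition}

\begin{proof}
The torus $\T^*$ is fibred by circles of length one in the direction $e_1$. On almost every circle, $\mu$ disintegrates into the masses $\operatorname{sgn}n_1$ at the crossings with the image of $\Sigma$. For a given circle, let $p$ be the number of crossings, $p'$ the number of good ones, and $p''$ the number of zeros in \eqref{Poisson}.

Good crossings are more than $h^{d+3}$ apart, so the discs given by Lemma \ref{zero} are disjoint. Each contains a zero. Hence at least $2p'-p''$ of them contain exactly one zero, and we match that zero with the corresponding crossing. The number of unmatched zeros and crossings is at most $3p''+p-4p'$. By Lemma \ref{count}(ii), \eqref{area} and Lemma \ref{good}, its mean over the circles is at most $C\eps\fn$. Since $\|\psi_s\|_{L^1}\le Cs$, the unmatched terms contribute at most $C\eps a$ to $\E|X-Y|$.

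In a matched pair, the point mass and the Poisson kernel have the same sign, by Lemma \ref{zero}. The width of the kernel and the distance from its centre to the point mass are $O(h^{d+4})=o(s)$. So the matched pairs contribute $o(s\fn)=o(1)$.

Finally, one integration by parts shows that the term $\varphi_1$ in \eqref{Poisson} contributes $O(s^2h^{-d})=O(h^{d-2})=o(1)$.
\end{proof}

\subsection{Fluctuations of the approximate Fermi surface}

\begin{proposition}\label{fluct}
For every $a\ge1$ there is $c(a)>0$, depending only on $a,d,\Gamma$, such that $\Prob(|X|\ge c\sqrt a)\ge c(a)$ for small $h$.
\end{proposition}

\begin{proof}
Write $X=\sum X_j$, where $X_j$ is the contribution of $\Sigma_j$. Then $|X_j|\le C$, and $X_j$ is supported within $s$ of the image of $\Sigma_j$. Let $R\ge1$ be a constant, and define a local average by
$$[f](k):=\int f(k+Rsy)\chi(y)\,dy,$$
where $0\le\chi\in C_0^\infty(\{|y|<1\})$ has integral one. Let $\mathcal B$ be the set of $k$ within $4Rs$ of the boundary of some piece. Then $\Prob(\mathcal B)=O(\fn s^2)=o(1)$.

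For $k\notin\mathcal B$ we may replace the nearby pieces by hyperplanes. This gives
\begin{equation}\label{plane}
X_j(k+Rsy)=(\nu_j\cdot e_1)^2\,\Psi'(\alpha_j+R\,\nu_j\cdot y)+o(1),\qquad|y|\le1,
\end{equation}
for some $\alpha_j=\alpha_j(k)\in\R$, where $\Psi(t)=\int_{\R^{d-1}}\psi_0(t,y')\,dy'$.

Let $Z(k)$ be the number of pieces within $2Rs$ of $k$. Then $\E Z\le CaR$, and Lemma \ref{pairs} gives $\E Z^2\le C(aR)^2$. Put
$$
Y_1:=\sum_j[X_j^2],\qquad Y_2:=\sum_{j\ne l}\big|[X_jX_l]\big| .
$$
By \eqref{plane}, $\E Y_1\ge ca$. Since $Y_1\le CZ/R$, we also have $\E Y_1^2\le Ca^2$. The Paley--Zygmund inequality gives $\Prob(Y_1\ge c_1a)\ge c_1$, with $c_1=c_1(d,\Gamma)>0$.

Fix $\theta\in(0,1)$. By Lemma \ref{pairs}, the pairs with $\theta_{jl}\le\theta$ contribute to $\E Y_2$ at most
$$\sum_{j\ne l,\ \theta_{jl}\le\theta}\E|X_jX_l|\le Ca^2\theta+o(1).$$
If $\theta_{jl}>\theta$ and $k\notin\mathcal B$, we insert \eqref{plane}, take $\nu_j\cdot y$ and $\nu_l\cdot y$ as two of the coordinates, and integrate by parts once in the first. This gives $|[X_jX_l]|\le C_\theta R^{-3}+o(1)$. At most $Z^2$ pairs occur, so
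$$
\E(1_{\mathcal B^c}Y_2)\le Ca^2\theta+C_\theta a^2/R+o(1).
$$
Choose $\theta$ small and then $R$ large, depending only on $a,d,\Gamma$. By Markov's inequality, there is a set of probability at least $c_1/2$ on which $Y_1\ge c_1a$, $Y_2\le c_1a/2$ and $Z\le CaR$.

For $k$ in this set, $[X^2](k)\ge c_1a/2$, and $|X|\le CaR$ in the ball of centre $k$ and radius $Rs$. Hence $[1_{X^2\ge c_1a/4}](k)\ge c/(aR^2)$. Integration in $k$ proves the proposition.
\end{proof}

\subsection{End of the proof of Theorem \ref{det}}

Let $E\notin\sigma(H)$. Then $N(E,k)$ is a constant $N_0$, and $Y=-(\cN-N_0)*\partial_1\psi_s$. Let $M_s(k)$ be the average of $(M(E,\cdot)-m)_+$ over the ball of centre $k$ and radius $s$. By \eqref{smooth},
$$|Y|\le C(m+1)+CM_s.$$
Choose $a$ so that the threshold $c\sqrt a$ in Proposition \ref{fluct} exceeds $C(m+1)+1$. Then $|X-Y|+CM_s\ge1$ with probability at least $c(a)$. By Proposition \ref{compare},
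$$
c(a)\le C\eps a+o(1)+C\,\E\big(M(E,\cdot)-m\big)_+ .
$$
The constants $a$ and $c(a)$ do not depend on $\eps$. We fix $\eps$ with $C\eps a\le c(a)/2$, and the theorem follows. \qed

\section{Proofs of the results on almost every medium}\label{S4}

From now on $\Prob$ and $\E$ refer to the law of $W$. All the coefficients in \eqref{three} satisfy \eqref{near} with $\eps_0$ multiplied by a constant depending on $d,\Gamma,K$. We keep $k$ in a bounded fundamental domain of $\Gamma^*$. Let $\Pi$ be the projection of $L^2(\T)$ onto the frequencies $|\gamma|\le6/h$, and put
$$
T=T(A,\rho,V):=h^2\big((D+k)\cdot A(D+k)+V\big)-\rho .
$$

\subsection{Proof of Theorem \ref{ran}}

\begin{lemma}\label{tail}
Assume \eqref{near} with $\eps_0$ small. If $\|u\|=1$, $|\lambda|\le1$ and $\|(T-\lambda)u\|\le h^{K/2}$, then $\|(1-\Pi)u\|\le Ch^{K/2}$.
\end{lemma}

\begin{proof}
Let $\mathrm w(\gamma)=\min\{1+(|\gamma|-5/h)_+,\,1/h\}^{K/2}$. Since $\mathrm w(\gamma)\le(1+|\gamma-\gamma'|)^{K/2}\mathrm w(\gamma')$, we have
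$$\|\mathrm w(D)fu\|\le C_K\|f\|_{C^K}\|\mathrm w(D)u\|.$$
For $|\gamma|\le5/h$ the weight equals one. For the other $\gamma$ we have $h^2|\gamma+k|^2-2\ge\frac12\langle h(\gamma+k)\rangle^2$. We move the terms containing $A-I$, $\rho-1$ and $V$ to the right hand side of the equation. Then $U=\|\mathrm w(D)\langle h(D+k)\rangle u\|$ satisfies
$$U\le C+C_K(\eps_0+h^2\|V\|_{C^K})\,U.$$
Hence $U\le C$. The lemma follows because $\mathrm w(\gamma)=h^{-K/2}$ for $|\gamma|>6/h$.
\end{proof}

\begin{proposition}\label{Minami}
Let $\eta_1=2h^{11K/10}$. For small $h$, all $k$ and all $m\ge1$, the probability that $H_W$ has at least $m$ Bloch eigenvalues with $|h^2\lambda_j(k)-1|\le\eta_1$ is at most $3h^{mK/20}$.
\end{proposition}

\begin{proof}
\emph{Step 1: conditioning.} Let $\mathcal T$ be the space of real trigonometric polynomials whose frequencies have coordinates in $[-L,L]$ in a fixed basis of $\Gamma^*$. We take the integer $L\le C/h$ so large that all $|\gamma|\le12/h$ occur. The values at the $\nu=(2L+1)^d$ points $x$ of the corresponding uniform grid in $\T$ are coordinates on $\mathcal T$. The grid integrates exactly the product of any two elements of $\mathcal T$. Hence there are vectors $f_x\in\operatorname{Ran}\Pi$ such that
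\begin{equation}\label{rankone}
\Pi U\Pi=\sum_xU(x)\,\langle\cdot,f_x\rangle f_x\qquad(U\in\mathcal T).
\end{equation}

We condition on the coefficients of $W$ outside $\mathcal T$. The remaining coefficients are uniformly distributed in a box whose sides exceed $\delta:=h^{K+d+2}$. Divide it into boxes with sides between $\delta$ and $2\delta$, and condition on one of these. Then $W=W_0+U$, where $W_0$ is fixed and $U$ is uniformly distributed in a centred box $\mathcal Q\subset\mathcal T$. In particular $\|U\|_{C^2}\le h^{-*}\delta$. We now let $A,\rho,V,T$ refer to $H_{W_0}$.

\emph{Step 2: linearization.} Let $T_U$ be the operator $T$ formed with the coefficients of $H_W$. In the third case of \eqref{three}, we multiply it on both sides by $f^{-1}$, where $f=e^{(d-2)U/2}$, and use
$$f^{-1}D\cdot f^2AD\,f^{-1}=D\cdot AD+f^{-1}\operatorname{div}(A\nabla f).$$
In all cases $T_U=T\pm\mathcal EU+O(h^{-*}\delta^2)$ in operator norm. Here $\mathcal EU$ acts by multiplication and equals, respectively,
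$$
h^2U,\qquad\rho U,\qquad2\rho U+\tfrac{d-2}2h^2D\cdot ADU .
$$
By the min-max principle, the number of Bloch eigenvalues in the statement is at most the number of eigenvalues of $T\pm\mathcal EU$ in $[-3\eta_1,3\eta_1]$.

Let $\tilde U$ be the orthogonal projection of the function $\pm\mathcal EU$ onto $\mathcal T$. Then $\pm\Pi(\mathcal EU)\Pi=\Pi\tilde U\Pi$. Join $T\pm\mathcal EU$ to $\tilde T:=T+\Pi\tilde U\Pi$ by a segment. By Lemma \ref{tail} and first order perturbation theory, the eigenvalues in $[-1,1]$ move along this segment with speed at most $h^{-*}\delta h^{K/2}\le\eta_1$. So it suffices to estimate the number $\mathsf M$ of eigenvalues of $\tilde T$ in $J=[-4\eta_1,4\eta_1]$.

\emph{Step 3: independent variables.} The map $U\mapsto\pm\tilde U$ is symmetric on $\mathcal T$ and bounded below by $h^2$. Thus $\tilde U$ is uniformly distributed in a symmetric convex body $\tilde{\mathcal Q}$ that contains $\{\max_x|\tilde U(x)|\le c\delta h^2\}$. Tile $\mathcal T$ by cubes of side $\delta'=\delta h^{d+3}$ in the grid coordinates. The cubes that meet $\tilde{\mathcal Q}$ lie in $(1+1/\nu)\tilde{\mathcal Q}$, whose volume is at most $3\operatorname{vol}\tilde{\mathcal Q}$. At the cost of a factor $3$, we may therefore assume that the $\tilde U(x)$ are independent and uniformly distributed in intervals of length $\delta'$.

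\emph{Step 4: spectral averaging.} We argue as in \cite{CGK}. Lemma \ref{tail} and \eqref{rankone} with $U=1$ give
$$\mathsf M\le2\operatorname{tr}\big(\Pi1_J(\tilde T)\big)=2\sum_x\langle1_J(\tilde T)f_x,f_x\rangle.$$
Let $\mathsf M_x$ be the value of $\mathsf M$ when $\tilde U(x)$ is replaced by an independent copy. This is a perturbation of rank one, so $\mathsf M_x\ge\mathsf M-1$. Consequently, for $j\ge1$,
$$
1_{\mathsf M\ge j}\le2\sum_x\langle1_J(\tilde T)f_x,f_x\rangle\,1_{\mathsf M_x\ge j-1}.
$$
For every self-adjoint $B$ and every vector $f$ one has $\int_\R\langle1_J(B+w\langle\cdot,f\rangle f)f,f\rangle\,dw\le|J|$, see \cite{SW}. We integrate each term first in $\tilde U(x)$ and obtain
$$
\Prob(\mathsf M\ge j)\le\frac{2\nu|J|}{\delta'}\,\Prob(\mathsf M\ge j-1).
$$
The factor is at most $h^{-*}h^{K/10}\le h^{K/20}$. Induction on $j$ ends the proof.
\end{proof}

For $l\in\mathbb N$, take a net of mesh $2^{-2Kl}$ in the set of pairs $(h,k)$ with $2^{-l-1}\le h\le2^{-l}$. It has $O(2^{2K(d+1)l})$ points. Near the value $1$, the functions $h^2\lambda_j(k)$ are Lipschitz in $(h,k)$ with constant $O(2^l)$. Let $m=40(d+2)$. If $M(h^{-2},k)>m$ for some pair in this range, then the event of Proposition \ref{Minami} occurs at a point of the net. This has probability
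$$O\big(2^{2K(d+1)l}\,2^{-2K(d+2)l}\big),$$
which is summable in $l$. The Borel--Cantelli lemma proves Theorem \ref{ran}. \qed

\subsection{Proof of Theorem \ref{main}}

Take $\eps_0$ so small that Theorem \ref{ran} holds and that Theorem \ref{det}, with $m=40(d+2)$, applies to every $H_W$. Almost surely, $(M(E,\cdot)-m)_+$ vanishes identically for all large $E$. By Theorem \ref{det}, all large $E$ belong to $\sigma(H_W)$. Only finitely many bands meet a bounded interval, so the number of gaps is finite. \qed

\appendix
\section{Quasimodes attached to KAM tori}\label{App}

Here we prove Proposition \ref{quasi}. A normal form of fixed order near a KAM torus, as in \cite{La,CdV}, is followed by non-resonant perturbation theory, as in \cite{FKT,Ka,Ve}. The second step gives an accuracy close to $h^K$ for $C^K$ coefficients, which is what Lemma \ref{zero} requires.

We use the KAM theorem in the following form.

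\begin{theorem}[P\"oschel \cite{Po}]\label{KAM}
Let $K\ge K_0$ and $\eps>0$. If $\|G-I\|_{C^K}$ is small enough, there are $\kappa>0$ and $\Theta,b,\omega$ as in the first sentence of Proposition \ref{quasi}, with the following property. For each $\sigma\in\Theta$ there are a real function $S$ on $\T$ and a diffeomorphism $\Phi$ of $\T$ such that, with $\zeta=b+\nabla S$,
$$
\zeta\cdot G\zeta=1,\qquad(2G\zeta)\circ\Phi=\Phi'\omega,\qquad|\omega\cdot\gamma|\ge\kappa|\gamma|^{-d}\quad(\gamma\in\Gamma^*\setminus0),
$$
and $\|S\|_{C^{K-4d}}+\|\Phi-\mathrm{id}\|_{C^{K-4d}}\le\eps$.
\end{theorem}

This is the main theorem of \cite{Po} for the Hamiltonian $\xi\cdot G(x)\xi$ on an annulus. That theorem gives a Whitney smooth family of Lagrangian invariant tori, close to the unperturbed family and of nearly full measure. By Fubini's theorem the family has nearly full measure on some energy level close to $1$, and we rescale this level to $1$ by homogeneity.

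\subsection*{Reduction to a transport operator}

Conjugate $h^2(D\cdot GD+q)-1$ on $\R^d$ by $e^{i(b\cdot x+S)/h}$. The result is
$$h(D\cdot G\zeta+G\zeta\cdot D)+h^2(D\cdot GD+q).$$
The unitary change of variables defined by $\Phi$ turns this operator into $h\mathcal L$, where
$$
\mathcal L=\omega\cdot D+h\mathcal L_2,\qquad\mathcal L_2=D\cdot\tilde GD+\tilde q .
$$
The coefficients $\tilde G,\tilde q$ are real, periodic and bounded in $C^{K-5d}$, and $|\tilde G-I|\le C\eps$. Bloch functions of $\mathcal L$ with quasimomentum $\xi$ correspond to the fibre $P(b/h+\xi)$.

\subsection*{A normal form}

Consider operators of the form
$$
Be^{i\xi\cdot x}=\sum_{\gamma\in\Gamma^*}B_\gamma(\xi+\gamma/2)\,e^{i(\xi+\gamma)\cdot x},
$$
where $B_\gamma(\xi)=0$ unless both $|\xi\pm\gamma/2|\le2\Lambda$. They are finite matrices in each fibre. Put
$$
|B|_{p,l}:=h^{-1}\sum_\gamma\langle\gamma\rangle^p\sup_{\xi,\ |\beta|\le l}\langle\xi\rangle^{|\beta|-2}|\partial^\beta B_\gamma(\xi)|,\qquad\varsigma:=h\Lambda=h^{1/20}.
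$$
The coefficients of $[B,B']$ are sums of the terms
$$B_\gamma(\xi+\gamma'/2)B'_{\gamma'}(\xi-\gamma/2)-B_\gamma(\xi-\gamma'/2)B'_{\gamma'}(\xi+\gamma/2).$$
The mean value theorem and Peetre's inequality give
\begin{equation}\label{comm}
|[B,B']|_{p,l}\le C_{p,l}\,\varsigma\,|B|_{p+l+4,l+1}|B'|_{p+l+4,l+1}.
\end{equation}
In the same way,
\begin{equation}\label{Sob}
\|B\|_{H^p\to H^p}\le C_ph^{-1}|B|_{p,0},\qquad\big\|[\langle D\rangle^p,B]\langle D\rangle^{-p}\big\|\le C_p\,\varsigma\,|B|_{p+3,0}.
\end{equation}
Hence, if $B$ is self-adjoint and $|B|_{p+3,0}=O(1)$, then $e^{itB}$ is uniformly bounded on $H^p$ for $|t|\le1$.

Let $\chi$ be a real smooth cutoff, equal to one for $|\xi|\le1$ and supported in $|\xi|\le2$. Put
$$Q:=h\,\chi(D/\Lambda)\mathcal L_2\chi(D/\Lambda),\qquad\ell:=\lfloor0.99K\rfloor.$$
Then $|Q|_{K-7d,l}=O(1)$ for every $l$.

\begin{lemma}\label{NF}
Let $L\in\mathbb N$, and let $K$ be large in terms of $L$ and $d$. There is a unitary periodic operator $\mathcal U$, uniformly bounded on $H^\ell$ in each fibre, such that
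$$\mathcal U^*(\omega\cdot D+Q)\,\mathcal U=F(D)+R.$$
Here $F$ satisfies Proposition \ref{quasi}(i), and $R=O(h^L)$ on $L^2$ and on $H^\ell$. The fibres of $\mathcal U-1$ and $R$ involve only frequencies of size at most $2\Lambda$. Their first two derivatives in the quasimomentum have norm at most $h^{-*}$, with an exponent independent of $L$.
\end{lemma}

\begin{proof}
Start with $Z_0=0$ and $R_0=Q$. Suppose that the operator has been brought to the form $\omega\cdot D+Z_j(D)+R_j$, up to an error $O(h^L)$ on $L^2$ and $H^\ell$. Suppose also that $Z_j=O(1)$ and $R_j=O(\varsigma^j)$ in the norms $|\cdot|_{p,l}$. Define a self-adjoint $B$ by $B_0=0$ and $B_\gamma=i(R_j)_\gamma/(\omega\cdot\gamma)$. Then $B=O(\varsigma^j)$, with a loss of $d$ in the index $p$, and
$$i[\omega\cdot D,B]=(R_j)_0(D)-R_j.$$
Conjugate by $e^{iB}$ and expand in commutators by Taylor's formula, to the order $20(L+1)+1$. By \eqref{comm} we obtain the same form at level $j+1$, with $Z_{j+1}=Z_j+(R_j)_0$. By \eqref{Sob}, the Taylor remainder is $O(h^L)$ on $L^2$ and $H^\ell$.

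After $20(L+1)$ steps, $R_j$ is itself $O(h^L)$. The total loss in the index $p$ depends only on $L$ and $d$. So all the norms $|\cdot|_{\ell+3,3}$ remain under control when $K$ is large.

We put $F=\omega\cdot\xi+Z_j$ at the last step. We have $|Z_j-Q_0|_{0,3}=O(\varsigma)$. For $|\xi|\le\Lambda$, the function $Q_0(\xi)$ is the mean over $\T$ of $h(\xi\cdot\tilde G\xi+\tilde q)$. This gives Proposition \ref{quasi}(i). Finally, the fibres of each $B$ and their first two derivatives have norm $O(1/h)$, which gives the last assertion.
\end{proof}

\subsection*{Proof of Proposition \ref{quasi}(ii)}

Let $\xi=\xi_0+te_1$ with $t$ real and $|t|\le h^{d+3}$. Let $\Pi_0$ be the projection onto the functions $e^{i(\xi+\gamma)\cdot x}$ with $|\gamma|\le\Lambda/2$. By \eqref{nonres}, the circle of centre $0$ and radius $h^{d+2}/2$ stays at distance at least $h^{d+2}/4$ from the spectrum of $F(D)$ on $\operatorname{Ran}\Pi_0$. It encloses only the eigenvalue $F(\xi)$.

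On this circle we expand the resolvent of $\Pi_0(F(D)+R)\Pi_0$ in a Neumann series, both in $L^2$ and in $H^\ell$. We find a simple eigenvalue $\lambda(t)=F(\xi)+O(h^L)$, with a normalized eigenvector $w(t)$ that is bounded in $H^\ell$. The first two derivatives of $\lambda$ and of the periodic part of $w$ are at most $h^{-*}$, with an exponent independent of $L$.

We now fix $L=L(d)$ large. Interpolation between these bounds gives $|\lambda'(t)-\partial_1F(\xi)|\le h$. So $\lambda(t_0)=0$ for some $|t_0|\le h^{d+4}$, and $v:=h\lambda'(t_0)$ has the required sign and size.

Next,
$$(F(D)+R-\lambda)w=(1-\Pi_0)Rw=O(\Lambda^{-\ell})\quad\text{in }L^2.$$
Since $\mathcal Uw$ is bounded in $H^\ell$, we also have $(h\mathcal L_2-Q)\,\mathcal Uw=O(\Lambda^{2-\ell})$. For $K_0$ large, $\Lambda^{2-\ell}=o(h^{9K/10})=o(r^2)$. Going back to the original variables, we obtain unit vectors $u(t)\in H^2(\T)$ such that
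$$
\big\|\big(P(b/h+\xi_0+te_1)-1-h\lambda(t)\big)u(t)\big\|\le r^2,\qquad\|\partial_t^ju(t)\|_{H^2}\le h^{-*}\quad(j\le2).
$$
Put $u_0=u(t_0)$ and $u_1=u'(t_0)$. Taylor's formula gives \eqref{qm} for real $|t|\le4r$. The vector in \eqref{qm} is a polynomial of degree at most three in $t$. So the same bound holds, up to an absolute constant, in the complex disc $|t|\le4r$. \qed

\end{document}
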